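# Transfer operators for functorial lifts between general linear groups: local theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the transfer operator between Kuznetsov formulas for an arbitrary functorial lift between $p$-adic general linear groups, allowing products and restrictions of scalars. Its kernel is a finite rational combination of exponential integrals over twisted tori. The tori and the coefficients depend only on the homomorphism of $L$-groups, so one formula serves all $p$-adic fields, including those of small residue characteristic. It follows that the kernel is a wave front holonomic distribution.

## 1. Introduction

### 1.1.

In [S1], Sakellaridis compared two relative trace formulas for $\mathrm{PGL}_2$ by means of the transform
$$\mathcal Gf(\xi)=\iint f(x)\,\psi^{-1}(x/u+\xi u)\,\eta(u)\,dx\,d^\times u .$$
Spectral considerations predict that some such operator exists. The surprise is its shape: it consists of Fourier transforms and rational maps. This is what permits the Poisson summation of [S2].

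The two sides of that comparison have the same dual group. Langlands' program "Beyond Endoscopy" [La1, La2] calls for a transfer operator for every homomorphism of $L$-groups. It is not clear a priori that these operators have any algebraic description, because they must encode the functorial lifts of all supercuspidal representations, however wildly ramified.

We prove that between general linear groups every transfer operator is a finite sum of operators of the same kind as $\mathcal G$. This includes symmetric and exterior powers, tensor products, and base change and automorphic induction for extensions that need not be Galois.

### 1.2.

Fix a finite group $\Gamma_0$ and two groups ${}^LH$, ${}^LG$, each of the form
$$\Big(\prod_j \mathrm{GL}_{n_j}(\mathbb C)^{\Gamma_0/\Gamma_j}\Big)\rtimes\Gamma_0 ,\qquad \Gamma_j\subset\Gamma_0 .$$
Let $\rho:{}^LH\to{}^LG$ be an algebraic homomorphism over $\Gamma_0$. These data do not refer to a field.

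Given a finite extension $F$ of $\mathbb Q_p$ and a surjection $\kappa_0:W_F\to\Gamma_0$, they define groups $H$ and $G=\prod_j\mathrm{GL}_{n_j}(E_j)$. The local Langlands correspondence [HT, He] gives a lift $\pi\mapsto\rho\pi$ of tempered representations. The regular Kuznetsov orbital integrals $O_a(f)$ of $f\in C_c^\infty(G)$ form a function on the torus $A_G=\prod_j(E_j^\times)^{n_j}$. We write $J_\pi$ for the Bessel distribution of $\pi$.

**Theorem** ("Matching", 5.1.1). *If $\rho$ has finite kernel, then for every $f\in C_c^\infty(G)$ there is an $f^H\in C_c^\infty(H)$ such that $J_\pi(f^H)=J_{\rho\pi}(f)$ for all tempered $\pi$. The function $\mathcal T_\rho f(b)=O_b(f^H)$ depends only on $f$. For injective $\rho$, the fundamental lemma holds for the whole Hecke algebra.*

For general $\rho$, the transfer $\mathcal T_\rho f$ is a distribution on $A_H$. This much follows quickly from a Paley–Wiener theorem of Beuzart-Plessis. Our subject is the kernel $K_\rho$ of $\mathcal T_\rho$, a distribution on $A_G\times A_H$.

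Write $A_G\times A_H$ as the twist by $\kappa_0$ of $\mathbb G_m^{\Omega_0}$, where $\Omega_0$ is a $\Gamma_0$-set. A *toric datum* $\mathcal D$ consists of:

- a finite group $\Gamma$ with a surjection onto $\Gamma_0$;
- a finite $\Gamma$-set $\Omega$, with invariant functions $e:\Omega\to\{\pm1\}$ and $t:\Omega\to\frac12\mathbb Z$;
- a $\Gamma$-stable subtorus $Q\subset\mathbb G_m^{\Omega_0\sqcup\Omega}$;
- a class $z\in H^1(\Gamma,\hat Q)$, and a virtual rational representation $\mathfrak r$ of $\Gamma$.

Each of the finitely many lifts $\kappa:W_F\to\Gamma$ of $\kappa_0$ twists $Q$ into a torus over $F$, with
$$Q_\kappa(F)\subset A_G\times A_H\times\prod_{v\in W_F\backslash\Omega}E_v^\times .$$
We write its points as $y=(a,b,(y_v))$. Let $\beta_\kappa$ be the finite order character of $Q_\kappa(F)$ with Langlands parameter $z\circ\kappa$. Let $dy$ be the measure defined by $\bigwedge d\log x_i$, where $(x_i)$ is a basis of characters of $Q$. We consider the integral
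$$\int_{Q_\kappa(F)}\Xi(a,b)\,\beta_\kappa(y)\prod_v\psi(e_v\operatorname{tr}y_v)\,|y_v|_{E_v}^{t_v}\,dy,\qquad \Xi\in C_c^\infty(A_G\times A_H),$$
regularized in the same way as a gamma integral. Namely, put
$$\psi_{R,t}(y)=\begin{cases}\psi(\operatorname{tr}y)1_{|y|\le R},&t>0,\\ \psi(\operatorname{tr}y)1_{|y|\le R}-1,&t<0,\end{cases}$$
and
$$\mathcal I_R(\mathcal D,\Xi)=\sum_\kappa\epsilon(\tfrac12,\mathfrak r\circ\kappa,\psi)\lim_{\delta\to0^+}\int_{Q_\kappa(F)}\Xi(a,b)\beta_\kappa(y)\prod_v\psi_{R,\,t_v-e_v\delta}(e_vy_v)\,|y_v|_{E_v}^{t_v-e_v\delta}\,dy .$$
For the data that occur below and large $R$, these integrals converge absolutely and the limits exist.

**Theorem** ("Toric formula", 5.2.1). *There are finitely many toric data $\mathcal D_i$ and rational numbers $c_i$, depending only on $\rho$, such that for all $F,\psi,\kappa_0$ and $\Xi$,*
$$K_\rho(\Xi)=\sum_ic_i\,\mathcal I_R(\mathcal D_i,\Xi)$$
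*as soon as $R$ is a sufficiently large power of the residue cardinality $q$.*

Each variable $y_v$ contributes a multiplicative convolution with $\psi(\pm\operatorname{tr}y)|y|^t$. Up to inversion and powers of the absolute value, this is a Fourier transform on $E_v$.

**Theorem** ("Singularities", 6.1.1). *The wave front set of $K_\rho$ lies in a finite union of conormal bundles. In particular, $K_\rho$ is a locally constant function on a dense open set.*

### 1.3.

Explicit transfer operators are known for spherical varieties of rank one [S4], with fundamental lemmas in the classical cases [Li]. They are also known for the lift from a torus to $\mathrm{SL}_2$ or $\mathrm{GL}_2$ [V, La2, S3]. For the stable trace formula, Sunohara [Su] establishes the existence of transfer operators, and Johnstone and Luo [JL] obtain partial formulas for symmetric powers of $\mathrm{GL}_2$ in odd residue characteristic. Over finite fields there is a general formula of Laumon and Letellier; see [Che]. We know of no earlier formula for general $\rho$ over a $p$-adic field.

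The idea that lifting should be described by algebraic integrals on tori twisted by the Weyl group is due to Kazhdan and Braverman–Kazhdan [Ka, BK]. Our formula also uses other finite groups; §2.2 explains why.

The proof has three steps.

1. We write Bessel distributions as iterated integrals of Rankin–Selberg gamma factors. This is a $p$-adic relative of the Mellin–Barnes recursions for real Whittaker functions [IS]; compare also [Ch].
2. We reduce any integral over tempered parameters to finitely many subgroups of the dual group whose identity components are tori. The tool is an idempotent in tom Dieck's Burnside ring [tD]. Euler characteristics of homogeneous spaces play a related role in Snaith's explicit Brauer induction [Sn].
3. For such subgroups, Brauer induction and abelian Fourier inversion finish the computation.

### 1.4.

Our results are local, and they take the local Langlands correspondence as an input. We do not prove a Poisson summation formula for $\mathcal T_\rho$, and we do not treat archimedean fields or other reductive groups. We make no attempt to minimize the number of terms.

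### 1.5. Notation

We fix a nontrivial character $\psi$ of $F$. For a finite extension $E$ we use $\psi_E=\psi\circ\operatorname{tr}$, its self-dual measure $dx$, and $d^\times x=dx/|x|_E$. The symbol $|\cdot|$ without a subscript is the extension of the absolute value of $F$. On $\mathrm{GL}_n(E)$ we use $|\det g|_E^{-n}\prod dg_{ij}$.

The inertia group is $I_F$, and $I_F^{r+}$ refers to the upper numbering. We fix a Frobenius element $\mathrm{Fr}$. The Plancherel measure is $\mu$, and $\omega_\pi$ is the central character of $\pi$. Mellin transforms are $\hat h(\chi)=\int h\chi\,d^\times y$. Lie algebras are denoted by gothic letters, and $S_k$ is the irreducible representation of $\mathrm{SL}_2(\mathbb C)$ of dimension $k$.

## 2. A baby case

### 2.1.

Let $E/F$ be quadratic, $H=E^\times$ and $G=\mathrm{GL}_2(F)$. In the coordinates of §3.1, the Bessel function of a representation $\Pi$ of $G$ is
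$$\omega_\Pi(a_2)\int\chi(-a_1)\,\gamma(\tfrac12,\Pi\otimes\chi^{-1},\psi)\,d\chi .$$
If $\Pi$ is the lift of a character $\theta$, then $\omega_\Pi=\theta\eta_{E/F}$, and the gamma factor is
$$\lambda_{E/F}(\psi)\int_{E^\times}\psi_E(y)\,\theta^{-1}(y)\,\chi(Ny)\,|y|_E^{1/2}\,d^\times y .$$
Multiplying by $\theta(b)^{-1}$ and integrating over $\chi$ and $\theta$ gives
$$K_\rho(\Xi)=\lambda_{E/F}(\psi)\int_{F^\times\times E^\times}\Xi\Big(\frac{-1}{Ny},\,x;\ \frac xy\Big)\,\eta_{E/F}(x)\,\psi_E(y)\,|y|_E^{1/2}\,d^\times x\,d^\times y .$$
This is a form of the Fourier transform underlying Venkatesh's thesis [V, S3].

### 2.2.

When $H=\mathrm{GL}_2$, one has to integrate over all of its tempered representations. Summing over characters of maximal tori gives the wrong answer, even on the supercuspidal spectrum. It counts three times the parameters whose projective image is a Klein four-group, and it misses the primitive ones.

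Both errors are corrected by one identity. Let $\mathrm{Eu}$ denote the Euler characteristic, and $D_n$ the dihedral group of order $2n$. For every closed solvable subgroup $\Lambda$ of $U=\mathrm{SO}(3)$,
$$\mathrm{Eu}\,(U/\mathrm O(2))^\Lambda+\mathrm{Eu}\,(U/\mathfrak S_4)^\Lambda-\mathrm{Eu}\,(U/D_4)^\Lambda-\mathrm{Eu}\,(U/D_3)^\Lambda=1 .$$
For $\Lambda=D_2,D_3,D_4$ this reads $3+4-6-0$, $\ 1+2-0-2$, and $1+2-2-0$. In all other cases a single term is nonzero. Proposition A.1 provides such an identity for every compact Lie group.

## 3. The Kuznetsov quotient

### 3.1. Orbital integrals and Bessel distributions

In this section $G=\mathrm{GL}_n(F)$. Everything extends factor by factor to the groups of §1.2.

Let $N$ be the upper triangular unipotent subgroup, with its usual character $\psi$, and let $P$ be the mirabolic subgroup. For $a=(a',a_n)\in A_G=(F^\times)^n$, define inductively
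$$\alpha(a)=a_n\begin{pmatrix}0&1\\ \alpha(a')&0\end{pmatrix},$$
starting from $\alpha(a_1)=a_1$. On the open Bruhat cell $N\alpha(A_G)N$ we have $dg=\Delta_G(a)\,dn_1\,d^\times a\,dn_2$ for a positive character $\Delta_G$. For $f\in C_c^\infty(G)$ and tempered $\pi$, put
$$O_a(f)=\iint f(n_1\alpha(a)n_2)\,\psi(n_1n_2)\,dn_1dn_2,\qquad J_\pi(f)=\sum_W(\pi(f)W)(1)\,\overline{W(1)} .$$
Here $W$ runs over an orthonormal basis of the Whittaker model, for the inner product given by integration over $N\backslash P$.

We use four known facts. Their normalizations agree with ours by [LM2, Lemma 4.4].

**(K1)** [BP1, §2.14] For $\Phi\in C_c^\infty(N\backslash G,\psi)$,
$$\Phi(1)=\int\sum_W\Big(\int_{N\backslash G}\Phi\overline W\Big)W(1)\,d\mu(\pi).$$

**(K2)** [BP2, §2] The following integrals converge absolutely and are equal:
$$\int_{A_G}O_a(f_1)\overline{O_a(f_2)}\,\Delta_G(a)\,d^\times a=\int J_\pi(f_1)\overline{J_\pi(f_2)}\,d\mu(\pi).$$

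**(K3)** [BP2, §2] The functions $\pi\mapsto J_\pi(f)$ are exactly those that come from regular functions on the Bernstein variety supported on finitely many components.

**(K4)** (Baruch, Chai, Lapid–Mao [LM1]; see also [CCL].) On the open cell, $J_\pi$ is a locally constant function $j_\pi$. Every point of $G$ has a neighborhood $C$ for which there is an $f\in C_c^\infty(G)$ with $j_\pi(\alpha(a))=\overline{O_a(f)}$ whenever $N\alpha(a)N$ meets $C$.

Formula (K1) remains true if $\Phi$ is square integrable and right invariant under an open subgroup, provided the inner integrals converge absolutely. To see this, truncate $\Phi$. The integrands for the truncations converge pointwise to the integrand for $\Phi$, and they converge in $L^1(\mu)$ by Parseval and Cauchy–Schwarz.

For $\xi\in C_c^\infty(A_G)$, set
$$\mathcal B_\pi(\xi)=\int\xi(a)\,j_\pi(\alpha(a))\,d^\times a .$$
This equals $J_\pi(f)$ for any $f$ supported in the open cell with $O(f)\Delta_G=\xi$.

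### 3.2. A recursion

**3.2.1. Proposition.** *For $\xi=\xi'\otimes\xi_n$, with $\sigma$ running over the tempered dual of $G'=\mathrm{GL}_{n-1}(F)$,*
$$\mathcal B_\pi(\xi)=\hat\xi_n(\omega_\pi)\int\omega_\sigma(-1)^{n-1}\,\gamma(\tfrac12,\pi\times\sigma^\vee,\psi)\,\mathcal B_\sigma(\xi')\,d\mu(\sigma).$$

*Proof.* Embed $G'$ in the upper left corner, and put $N'=N\cap G'$. Let $N_1,N_2$ be the unipotent radicals of types $(1,n-1)$ and $(n-1,1)$, and let $w=\left(\begin{smallmatrix}0&1\\1_{n-1}&0\end{smallmatrix}\right)$. The map $(z,u_1,h,u_2)\mapsto zu_1whu_2$ is an open embedding of $F^\times\times N_1\times G'\times N_2$ in $G$.

Choose test measures $m_i$ on $N_i$ with $\int\psi\,dm_i=1$, and a test measure $m'$ on the open cell of $G'$ representing $\xi'$. Then $\xi$ is represented by
$$m=(\xi_n\,d^\times z)*m_1*\delta_w*m'*m_2 .$$
We have $J_\pi(m)=W_m(1)$, where the vector $W_m$ is characterized by $\langle W_m,W\rangle=\int\overline{W(g^{-1})}\,dm(g)$.

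Define $\phi\in C_c^\infty(N'\backslash G',\psi)$ by requiring that, for all Whittaker functions $W'$ on $G'$,
$$\int_{N'\backslash G'}\phi\,\overline{W'}=\int\overline{W'(h^{-1})}\,dm'(h).$$
By the theorem of Gelfand and Kazhdan, $\phi$ is the restriction of some $W_0$ in the Whittaker model of $\pi$. The characterization of $W_m$ gives $W_m=\pi(\xi_n d^\times z*m_1*\delta_w)W_0$. Therefore
$$\mathcal B_\pi(\xi)=\hat\xi_n(\omega_\pi)\,W_0(w).$$

Put $\Phi(h)=W_0(wh)$. Up to the usual involution of $G'$, this is a vector in the Kirillov model of $\pi^\vee$, so it is square integrable. For $W'$ in the Whittaker model of a tempered $\sigma$, the local functional equation [JPSS, Theorem 2.7] at $s=\frac12$ reads
$$\int_{N'\backslash G'}\Phi\,\overline{W'}=\omega_\sigma(-1)^{n-1}\gamma(\tfrac12,\pi\times\sigma^\vee,\psi)\int_{N'\backslash G'}\phi\,\overline{W'} .$$
Both integrals converge absolutely by temperedness. Now apply (K1) to $\Phi$, and observe that $\sum_{W'}(\int\phi\overline{W'})\,W'(1)=J_\sigma(m')=\mathcal B_\sigma(\xi')$. ∎

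By (K3), the integrand is supported on finitely many components, independently of $\pi$. We may therefore iterate. With $\sigma_n=\pi$, we obtain
$$\mathcal B_\pi(\xi)=\int\hat\xi(\omega_{\sigma_1},\dots,\omega_{\sigma_n})\prod_{m=1}^{n-1}\omega_{\sigma_m}(-1)^m\,\gamma(\tfrac12,\sigma_{m+1}\times\sigma_m^\vee,\psi)\,d\mu(\sigma_m).\tag{3.1}$$
Here $\sigma_m$ runs over the tempered representations of $\mathrm{GL}_m(F)$ whose parameter is trivial on $I_F^{r+}$, and $r$ is any integer that is large enough in terms of $\xi$.

### 3.3. Arbitrary test functions

Let $f\in C_c^\infty(G)$. Exhaust $A_G$ by an increasing sequence of compact open sets $A_k$, and put $\xi_k=1_{A_k}O(f)\Delta_G$.

**3.3.1. Lemma.** *We have $\mathcal B_\pi(\xi_k)\to J_\pi(f)$, uniformly on each component of the tempered dual.*

*Proof.* Let $A^f$ be the open set of those $a$ for which $N\alpha(a)N$ meets the support of $f$. Let $j_\pi^f$ be the restriction of $j_\pi\circ\alpha$ to $A^f$.

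The space $C_c^\infty(G)$ has countable dimension, and $G$ has countably many compact open subsets. Hence, by (K2) and (K4), all the $j_\pi^f$ lie in an increasing union of finite-dimensional subspaces $\mathcal V_m\subset L^2(A^f,\Delta_G)$.

The condition $j_\pi^f\in\mathcal V_m$ says that $\mathcal B_\pi(\xi)=0$ for all $\xi\in C_c^\infty(A^f)$ annihilating $\mathcal V_m$. By (K3), it defines a closed analytic subset of the compact torus parametrizing a given component. By Baire's theorem, this subset is the whole torus for some $m$. The coordinates of $j_\pi^f$ in $\mathcal V_m$ have the form $\mathcal B_\pi(\xi)$, so $\|j_\pi^f\|$ is bounded on the component.

By Cauchy–Schwarz, $\mathcal B_\pi(\xi_k)$ converges uniformly there. By (K2), it converges to $J_\pi(f)$ in $L^2(\mu)$. Both limits are continuous and $\mu$ has full support, so they agree. ∎

## 4. Integrals over Langlands parameters

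### 4.1. A measure on parameters

Let $U$ be a compact Lie group with a surjection onto $\Gamma_0$, with kernel $U'$. Let $X(U)$ be the set of continuous lifts $\varphi:W_F\to U$ of $\kappa_0$.

Such a lift is determined by $\tau=\varphi|_{I_F}$, which has finite image, and by $u=\varphi(\mathrm{Fr})$. For a given $\tau$, the set $\mathcal F_\tau$ of possible $u$ is either empty or a torsor under the centralizer $C_\tau$ of $\tau$ in $U'$.

For each $U'$-orbit of $\tau$ with $\mathcal F_\tau\neq\emptyset$, take the probability measure on pairs $(\tau,u)$ that is invariant in $\tau$ and Haar in $u$. Let $\nu_U$ be the sum of these measures. The subset $X_r(U)$ of parameters trivial on $I_F^{r+}$ involves finitely many orbits, so it has finite measure.

For a representation $V$ of $U$, we regard $L(s,V)=L(s,V\circ\varphi)$ as a function on $X(U)$, and likewise $\epsilon(s,V)$ and $\gamma(s,V)$. In particular,
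$$L(0,V)^{-1}=\det\big(1-u\mid V^{\tau(I_F)}\big).$$

The measure is compatible with Shapiro's lemma. If $U=U_1^{\Gamma_0/\Gamma_j}\rtimes\Gamma_0$, then $U'$-classes in $X(U)$ correspond to classes of homomorphisms $W_{E_j}\to U_1$. The group $C_\tau$ is a product of $f$ copies of the centralizer over $E_j$, where $f$ is the residue degree. The Frobenius over $E_j$ is a product of $f$ independent Haar-distributed factors, so it is Haar-distributed.

### 4.2. The Plancherel measure

Take $\Gamma_0=1$ for the moment. For a sequence $d=(m_k)$ with $\sum km_k=m$, put $U_d=\prod_k\mathrm U(m_k)$. The representation $\bigoplus_k\mathbb C^{m_k}\otimes S_k$ attaches to each $\varphi\in X(U_d)$ a tempered representation $\pi$ of $\mathrm{GL}_m(F)$.

**4.2.1. Lemma.** *The Plancherel measure is the sum over $d$ of the images of*
$$\omega_\pi(-1)^{m-1}\,\big[\gamma(s,\pi\times\pi^\vee,\psi)\,L(s,\mathfrak u_d)\big]_{s=0}\ d\nu_{U_d}.$$
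*The expression in brackets is jointly continuous in $\varphi$ and $s$ near $s=0$.*

*Proof.* The factor $L(s,\mathfrak u_d)$ cancels the contribution of the $\mathrm{SL}_2$-invariants to $L(s,\pi\times\pi^\vee)^{-1}$. This gives continuity.

Suppose that $\pi$ is induced from discrete series $\pi_1,\dots,\pi_l$, where $\pi_i$ has degree $n_i$ and has $t_i$ unramified self-twists. The formula of Hiraga–Ichino–Ikeda, in the form [BP1, §2.13], gives the Plancherel density as
$$\omega_\pi(-1)^{m-1}\Big(\prod n_i\Big)^{-1}\lim_{s\to0}\zeta_F(s)^l\,\gamma(s,\pi\times\pi^\vee,\psi).$$
In that formula the circle of unramified twists of $\pi_i$ has mass $n_i/t_i$. One also divides by $b!$ for each inertial class that occurs $b$ times.

Consider such a class. Its contribution to $\varphi$ is $\bigoplus_{i=1}^b\sigma\otimes\chi_i$, with $\sigma$ irreducible and $\chi_i$ unramified. The restriction $\sigma|_{I_F}$ has $t$ distinct constituents, which Frobenius permutes cyclically. So the corresponding factor of $C_\tau$ is $\mathrm U(b)^t$, and the numbers $z_i=\chi_i(\mathrm{Fr})^t$ are distributed under $\nu$ as the eigenvalues of a Haar element of $\mathrm U(b)$. Their density is $\frac1{b!}\prod_{i\ne j}(1-z_i/z_j)$.

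On the other hand, the same class contributes $t^b\prod_{i\ne j}(1-z_i/z_j)$ to $\lim_{s\to 0}\zeta_F(s)^lL(s,\mathfrak u_d)^{-1}$. Hence the two measures agree. ∎

### 4.3. Reduction to a subgroup

**4.3.1. Lemma.** *Let $M\subset U$ be a closed subgroup that surjects onto $\Gamma_0$. For every bounded $U'$-invariant Borel function $\Phi$ supported on some $X_r(U)$,*
$$\int_{X(M)}\Phi\cdot L(0,\mathfrak u/\mathfrak m)^{-1}\,d\nu_M=\int_{X(U)}\Phi(\varphi)\ \mathrm{Eu}\,(U/M)^{\varphi(W_F)}\,d\nu_U(\varphi).$$

*Proof.* Fix $\tau$. The orbits of $C_\tau$ on the compact manifold $(U/M)^{\tau(I_F)}$ are open, as one sees on tangent spaces. They correspond to the $(M\cap U')$-classes of those $U'$-conjugates of $\tau$ that take values in $M$.

We treat one orbit at a time. Thus we assume that $\tau(I_F)\subset M$ and that the orbit is $C/D$, where $C=C_\tau$ and $D=C\cap M$. If $\mathcal F_\tau\cap M$ is empty, the orbit contributes to neither side. Otherwise consider
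$$C\times^D(\mathcal F_\tau\cap M)\longrightarrow\mathcal F_\tau,\qquad[c,u]\mapsto cuc^{-1}.$$
This is a map between compact manifolds of the same dimension. With respect to the invariant probability measures, its Jacobian is
$$\det(1-\operatorname{Ad}u\mid\mathfrak c/\mathfrak d)=L(0,\mathfrak u/\mathfrak m)^{-1}.$$
The determinant is nonnegative because $\operatorname{Ad}u$ is orthogonal.

The fiber over $u$ is the set of fixed points of $u$ on $C/D$. By Sard's theorem it is finite for almost all $u$, and then its cardinality equals its Euler characteristic. The change of variables formula gives the result. ∎

### 4.4. Finite extensions of tori

Assume now that the identity component $T$ of $M$ is a torus. Put $\Gamma=M/T$ and $\Gamma'=\ker(\Gamma\to\Gamma_0)$. For a lift $\kappa:W_F\to\Gamma$ of $\kappa_0$, let $\nu_\kappa$ be the measure of §4.1 formed with $(\Gamma,\kappa)$ in place of $(\Gamma_0,\kappa_0)$. Its definition does not require $\kappa$ to be surjective. Then
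$$\nu_M=|\Gamma'|^{-1}\sum_\kappa\nu_\kappa .\tag{4.1}$$
Indeed, let $\bar C$ be the image of $C_\tau$ in $\Gamma'$. The orbit of $\tau$ splits into $|\Gamma'|/|\bar C|$ orbits of $T$, and $\mathcal F_\tau$ meets $|\bar C|$ components of $M$. This gives $|\Gamma'|$ pieces of equal mass.

Let $(M_j,\theta_j)$ be a finite family of characters of open subgroups of $M$, such that $\bigoplus_j\operatorname{Ind}_{M_j}^M\theta_j$ is faithful. Put $\Sigma=\bigsqcup_jM/M_j$ and $Y=\mathbb G_m^\Sigma$. By class field theory, a lift $\varphi$ of $\kappa$ defines a unitary character $\theta_\varphi=(\theta_{\varphi,v})$ of
$$Y_\kappa(F)=\prod_{v\in W_F\backslash\Sigma}E_v^\times .$$

**4.4.1. Lemma.** *There are a $\Gamma$-stable subtorus $Q\subset Y$ and a class $z\in H^1(\Gamma,\hat Q)$, depending only on $M$ and the $\theta_j$, with the following property. For every $F$ and $\kappa$, and every integrable function $h$ on $Y_\kappa(F)$ invariant under an open subgroup,*
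$$|\epsilon(0,\mathfrak m\circ\kappa)|\,L(1,\mathfrak m\circ\kappa)\int\hat h(\theta_\varphi)\,d\nu_\kappa(\varphi)=\int_{Q_\kappa(F)}h(y)\,\beta_\kappa(y)\,dy ,$$
*and both integrals converge absolutely.*

*Proof.* The monomial representation embeds $M$ in $\mathrm U(1)^\Sigma\rtimes\Gamma$. Dual to the inclusion $T\subset\mathrm U(1)^\Sigma$ is an exact sequence of tori with $\Gamma$-action,
$$1\to Q\to Y\to S\to1,\qquad X^*(S)=X_*(T).$$
The image of $M$ in $(\mathrm U(1)^\Sigma/T)\rtimes\Gamma$ is the graph of a cocycle $z$, and $M$ is the full preimage of this graph.

By functoriality of the Langlands correspondence for tori, every $\theta_\varphi$ restricts to $\beta_\kappa$ on $Q_\kappa(F)$. Lifts $\varphi$ exist: extend $\beta_\kappa$ to a unitary character of $Y_\kappa(F)$, and adjust its parameter by a coboundary.

The $T$-classes of lifts form a torsor under $H^1(W_F,T)$, which is the unitary dual of $S_\kappa(F)$. The measure $\nu_\kappa$ induces on this torsor the Haar measure for which $H^1(W_F/I_F,T^{I_F})$ has mass one. That subgroup is the annihilator of the parahoric subgroup $S_\kappa(F)_0$; see [Ha, §3.3].

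By the conductor formula of Gross and Gan [GG], the volume of $S_\kappa(F)_0$ for the form $\bigwedge d\log x_i$ is
$$|\epsilon(0,\mathfrak m\circ\kappa)|^{-1}L(1,\mathfrak m\circ\kappa)^{-1}.$$
So the measure on the left side of the lemma is dual to the measure defined by that form.

Fix one lift $\varphi_1$, and push $h\theta_{\varphi_1}$ forward along the open homomorphism $Y_\kappa(F)\to S_\kappa(F)$. The result is integrable and invariant under an open subgroup. The same holds for $|h|$, so the fiber integrals converge absolutely. The three volume forms are compatible with the exact sequence. Fourier inversion at the identity of $S_\kappa(F)$ is now the stated formula. ∎

### 4.5. Abelianization

Let $\mathbf V=(V_s)$ be a finite family of virtual representations of $U$, indexed by $s\in\frac12\mathbb Z$. For small $\delta>0$, put
$$\gamma_\delta(\mathbf V)=\prod_s\gamma(s+\delta,V_s).$$
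We call $\mathbf V$ *admissible* if, as $\delta\to0^+$, the function $\gamma_\delta(\mathbf V)L(\delta,\mathfrak u)$ converges uniformly on every $X_r(U)$. We denote its limit by $g_{\mathbf V}$.

Suppose also that for each orbit $\Gamma_0/\Gamma_j$ in $\Omega_0$ we are given a character of the preimage of $\Gamma_j$ in $U$. These attach to each $\varphi\in X(U)$ a character $\omega_\varphi$ of $A_G\times A_H$.

**4.5.1. Theorem.** *There are finitely many toric data $\mathcal D_i$ and rational numbers $c_i$, depending only on $U$, $\mathbf V$ and these characters, with the following property. Whenever $\mathbf V$ is admissible and the integer $r$ is sufficiently large,*
$$\int_{X_r(U)}\hat\Xi(\omega_\varphi)\,g_{\mathbf V}(\varphi)\,d\nu_U(\varphi)=\sum_ic_i\,\mathcal I_R(\mathcal D_i,\Xi),\qquad R=q^{\,r+1-c(\psi)}.$$
*Here $\mathfrak p^{c(\psi)}$ is the largest fractional ideal on which $\psi$ is trivial.*

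*Proof.* *Step 1: reduction to one subgroup.* The closure of $\varphi(W_F)$ has an abelian identity component, because $\varphi(I_F)$ is finite. Insert the identity of Proposition A.1 into the integral. Subgroups that do not surject onto $\Gamma_0$ give empty fixed point sets, so we discard them. To the others we apply Lemma 4.3.1 and (4.1).

We obtain a rational combination, independent of $F$, of expressions
$$\sum_\kappa\lim_{\delta\to0^+}\int_{X_r(M)}\hat\Xi(\omega_\varphi)\,\gamma_\delta(\mathbf V)\,L(\delta,\mathfrak m)\,d\nu_\kappa ,$$
with $M$ as in §4.4. Each limit exists by admissibility.

Let $\mathbf V'$ be the restriction of $\mathbf V$ to $M$, with $\mathfrak m$ subtracted from $V_0$. The factor $\gamma(\delta,\mathfrak m)L(\delta,\mathfrak m)$ depends only on $\kappa$ and has a nonzero limit. So the term indexed by $\kappa$ equals
$$\epsilon(\tfrac12,\mathfrak m)\,\lim_{\delta\to0^+}|\epsilon(0,\mathfrak m)|\,L(1,\mathfrak m)\int_{X_r(M)}\hat\Xi(\omega_\varphi)\,\gamma_\delta(\mathbf V')\,d\nu_\kappa .\tag{4.2}$$

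*Step 2: Brauer induction.* Every representation of $M$ is an integral combination of representations induced from characters of open subgroups. To prove this we may assume that $\Gamma$ is nilpotent, by Brauer's theorem for $\Gamma$.

In an irreducible representation of dimension greater than one, either the image of $T$ is noncentral, or the image of $M$ is nilpotent and nonabelian. In both cases the image of $M$ has a noncentral normal abelian subgroup containing the image of $T$. The representation is then induced from a proper open subgroup, and we conclude by induction on the dimension.

Accordingly, write $\mathbf V'$ as a sum of terms $e_j\operatorname{Ind}_{M_j}^M\theta_j^{-e_j}$ in degrees $s_j$, with $e_j=\pm1$. By adding and subtracting a faithful representation in degree $\frac12$, we arrange that $\bigoplus_j\operatorname{Ind}\theta_j$ is faithful. Put
$$\Omega=\bigsqcup_jM/M_j,\qquad t_j=\begin{cases}1-s_j,&e_j=1,\\ s_j,&e_j=-1,\end{cases}\qquad\mathfrak r=\mathfrak m+\sum_je_j\,\mathbb C[M/M_j].$$
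We use the inductivity of gamma factors, the identity $\lambda_{E/F}(\psi)=\epsilon(\frac12,\operatorname{Ind}1,\psi)$, and the relation $\gamma(s,\chi,\psi)\gamma(1-s,\chi^{-1},\psi^{-1})=1$. They give
$$\epsilon(\tfrac12,\mathfrak m)\,\gamma_\delta(\mathbf V')=\epsilon(\tfrac12,\mathfrak r)\prod_{v\in W_F\backslash\Omega}\gamma\big(1-t_v+e_v\delta,\ \theta_{\varphi,v}^{-1},\ \psi_{E_v}^{e_v}\big).\tag{4.3}$$

*Step 3: the cutoff.* Take $r$ so large that every $\kappa$ is trivial on $I_F^{r+}$. By faithfulness, $\varphi\in X_r(M)$ if and only if every $\theta_{\varphi,v}$ is trivial on $I_F^{r+}$.

Let $E=E_v$ have ramification index $e_E$ and different exponent $d_E$ over $F$. Beyond its last break, the Herbrand function is $x\mapsto e_Ex-(d_E-e_E+1)$. So the condition on $\theta_{\varphi,v}$ is triviality on $1+\mathfrak p_E^k$, where $k=e_E(r+1)-d_E$.

The average of $\psi_E(yu)$ over $u\in1+\mathfrak p_E^k$ is $\psi_E(y)1_{|y|\le R}$, with $R$ as in the statement. Hence Tate's functional equation gives, for unitary $\chi$ and $t>0$,
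$$\int_{E^\times}\psi_{R,t}(\pm y)\,\chi(y)\,|y|_E^t\,d^\times y=\begin{cases}\gamma(1-t,\chi^{-1},\psi_E^{\pm1}),&\chi(1+\mathfrak p_E^k)=1,\\0,&\text{otherwise.}\end{cases}\tag{4.4}$$
The same formula holds for $t<0$. Indeed, the analytic continuations of the integrals of $\chi(y)|y|_E^t$ over $|y|\le1$ and over $|y|>1$ add up to zero. For either sign of $t$, the integrand is integrable.

*Step 4: Fourier inversion.* Adjoin the characters indexed by $\Omega_0$ to the family $(\theta_j)$, and put
$$h=\Xi(a,b)\prod_v\psi_{R,\,t_v-e_v\delta}(e_vy_v)\,|y_v|_{E_v}^{t_v-e_v\delta}.$$
By (4.3) and (4.4),
$$\epsilon(\tfrac12,\mathfrak r)\,\hat h(\theta_\varphi)=\epsilon(\tfrac12,\mathfrak m)\,1_{X_r(M)}(\varphi)\,\hat\Xi(\omega_\varphi)\,\gamma_\delta(\mathbf V').$$
Lemma 4.4.1 now identifies (4.2) with the term indexed by $\kappa$ in $\mathcal I_R(\mathcal D,\Xi)$, where $\mathcal D=(\Gamma,\Omega,e,t,Q,z,\mathfrak r)$. No choice in the construction of $\mathcal D$ involved the field. ∎

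## 5. The transfer operator

### 5.1. Matching and the fundamental lemma

For $f\in C_c^\infty(G)$, $\xi_G\in C_c^\infty(A_G)$ and $\xi_H\in C_c^\infty(A_H)$, define
$$\langle\mathcal T_\rho f,\xi_H\rangle=\int J_{\rho\pi}(f)\,\overline{\mathcal B_\pi(\bar\xi_H)}\,d\mu(\pi),$$
$$K_\rho(\xi_G\otimes\xi_H)=\int\mathcal B_{\rho\pi}(\xi_G)\,\overline{\mathcal B_\pi(\bar\xi_H)}\,d\mu(\pi).\tag{5.1}$$
Only finitely many components contribute. By Lemma 3.3.1, $\langle\mathcal T_\rho f,\xi_H\rangle=\lim_kK_\rho(\xi_k\otimes\xi_H)$. Thus, for every $f$,
$$\mathcal T_\rho f(b)=\int_{A_G}K_\rho(a,b)\,O_a(f)\,\Delta_G(a)\,d^\times a ,$$
where the integral is an improper one with values in distributions.

**5.1.1. Theorem.**

1. *If $\rho$ has finite kernel, then for every $f$ there is an $f^H\in C_c^\infty(H)$ with $J_\pi(f^H)=J_{\rho\pi}(f)$ for all tempered $\pi$. Any such function satisfies $O(f^H)=\mathcal T_\rho f$.*
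2. *Assume that $\rho$ is injective and that $\kappa_0$ and $\psi$ are unramified. If $f$ is spherical, one may take $f^H$ spherical, with Satake transform*
$$\operatorname{Sat}f^H(\pi)=\operatorname{Sat}f(\rho\pi)\cdot L(1,\pi,\hat{\mathfrak g}/\hat{\mathfrak h})^{-1}.$$

The Satake transform is normalized to send the characteristic function of the standard maximal compact subgroup to $1$. In the language of [S1], part 2 matches the nonstandard basic functions attached to $L(1,\mathrm{Ad})$ on the two sides, together with all their Hecke translates.

*Proof.* The Bernstein variety is the variety of semisimple parameters. Composition with $\rho$ is a morphism, because it carries unramified twists to unramified twists by monomials.

We check that only finitely many components map to a given one. Choose a finite Galois extension $L$, splitting $\kappa_0$, such that the parameters in the given component are trivial on $I_L$. If $\rho\circ\varphi$ lies in that component, then $\varphi(I_L)\subset\ker\rho$. This finite group is central in $\hat H$, and $\varphi(W_L)\subset\hat H$. So $\varphi|_{I_L}$ factors through $\mathfrak o_L^\times$ modulo $|\ker\rho|$-th powers, which is a fixed finite group. There are therefore finitely many classes of $\varphi|_{I_F}$.

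Part 1 now follows from (K3) and (K2).

For part 2, the unramified Rankin–Selberg computation gives $J_\Pi(f)=\operatorname{Sat}f(\Pi)/L(1,\Pi,\mathrm{Ad})$ if $\Pi$ is spherical, and $J_\Pi(f)=0$ otherwise. The same holds on $H$. Since $\rho$ is injective, $\rho\pi$ is spherical exactly when $\pi$ is. Finally, $L(1,\pi,\hat{\mathfrak g}/\hat{\mathfrak h})^{-1}$ is a regular function of the Satake parameter, so it is a Satake transform. ∎

### 5.2. The toric formula

**5.2.1. Theorem.** *There are finitely many toric data $\mathcal D_i$ and rational numbers $c_i$, depending only on $\rho$, such that for all $F,\psi,\kappa_0,\Xi$ and all sufficiently large powers $R$ of $q$,*
$$K_\rho(\Xi)=\sum_ic_i\,\mathcal I_R(\mathcal D_i,\Xi).$$

*Proof.* We may assume that $\Xi=\xi_G\otimes\xi_H$. Substitute (3.1) into (5.1), for every factor of $G$ and of $H$. For large $r$, this expresses $K_\rho(\Xi)$ as an integral over $\pi$ and all the auxiliary representations $\sigma_m$, each with parameter trivial on $I_F^{r+}$. (For a factor over $E_j$, the groups $I_F^{r+}$ are cofinal in the ramification filtration of $E_j$.)

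Apply Lemma 4.2.1 to each Plancherel measure, and then Shapiro's lemma. We obtain a finite sum, indexed by the choices of the sequences $d$, of integrals over spaces $X_r(U)$. Here $U$ is the semidirect product of $\Gamma_0$ with the product of the corresponding groups $U_d^{\Gamma_0/\Gamma_j}$.

The Mellin transforms in (3.1) combine to give $\hat\Xi(\omega_\varphi)$. The character $\omega_\varphi$ is formed from determinants on the $G$ side and from inverse determinants on the $H$ side. The rest of the integrand is the limit, as $\delta\to0^+$, of $L(\delta,\mathfrak u)$ times a product of factors of three kinds:

- the factors $\gamma(\frac12+\delta,\sigma_{m+1}\times\sigma_m^\vee)$ on the $G$ side, and their inverses on the $H$ side;
- one adjoint gamma factor at $\delta$ for each Plancherel measure;
- signs $\omega(-1)$, which we write as limits of $\gamma(\frac12+\delta,\omega\oplus\omega^{-1})$.

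Inverses appear on the $H$ side because the central gamma factors of tempered pairs have absolute value one. The convergence is uniform on $X_r(U)$, by temperedness and Lemma 4.2.1.

Each factor is the gamma factor, over some $E_j$, of a representation of $U_j\times\mathrm{SL}_2(\mathbb C)$, where $U_j\subset U$ is the preimage of $\Gamma_j$. We induce it to $U\times\mathrm{SL}_2(\mathbb C)$. This introduces a power of $\lambda_{E_j/F}(\psi)=\gamma(\frac12,\mathbb C[\Gamma_0/\Gamma_j])$, which is a factor of the same type. We then remove $\mathrm{SL}_2$ by the identity
$$\gamma(s,V\otimes S_k)=\prod_{i=0}^{k-1}\gamma\big(s+\tfrac{k-1}2-i,\ V\big).$$

The integrand is now $\hat\Xi(\omega_\varphi)\,g_{\mathbf V}$ for an admissible family $\mathbf V$. The groups $U$, the families $\mathbf V$ and the determinant characters were all constructed from $\rho$ alone. Theorem 4.5.1 completes the proof. ∎

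## 6. Singularities of the kernel

### 6.1.

Fix $F$. The $\mathcal C^{\exp}$-functions on a semialgebraic set, possibly with integer variables, are the complex linear combinations of products of functions $\ell$, $q^{\ell}$ and $\psi(g)$. Here $\ell$ and $g$ are definable, with values in $\mathbb Z$ and $F$ respectively. This class is closed under absolutely convergent integration and under pointwise limits in an integer parameter [CGH].

A distribution is *of class $\mathcal C^{\exp}$* if its value on a ball is a $\mathcal C^{\exp}$-function of the center and radius. By the theorem of Aizenbud and Cluckers [AC], the wave front set of such a distribution lies in a finite union of conormal bundles of strictly differentiable submanifolds. So the last theorem of the introduction follows from the next statement.

**6.1.1. Theorem.** *The distribution $K_\rho$ is of class $\mathcal C^{\exp}$.*

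*Proof.* Since the field is fixed, we can repeat the proof of Theorem 4.5.1 without the parameter $\delta$. Fix one term $(M,\kappa)$ from Step 1. Replace $M$ by the preimage of $\kappa(W_F)$, which does not change $\nu_\kappa$.

By the description in §5.2, the function $g_{\mathbf V}L(0,\mathfrak u/\mathfrak m)^{-1}$ is a product of factors of the following two kinds. In both, $V$ is a true representation of $M$ and $s\in\frac12\mathbb Z$.

(a) The factors $\epsilon(s,V)^{\pm1}$.

(b) The factors $L(s,V)^{-1}$, the factors $L(s,V)$ with $s>0$, and the factors $\det(-q^{-s}\varphi(\mathrm{Fr})\mid V^{\varphi(I_F)})^{\pm1}$. The last of these come from the epsilon factors of $V\otimes S_k$.

Brauer induction reduces type (a) to characters.

For type (b), write an irreducible $V$ as $\operatorname{Ind}_{M_1}^MV_1$, with $M_1$ open and $T$ acting on $V_1$ by scalars. Let $E$ be the extension with $W_E=\varphi^{-1}(M_1)$. The subspace $V_1^{\varphi(I_E)}$ is stable under $T\varphi(W_E)=M_1$. If it is nonzero, it is all of $V_1$. In that case $M_1$ acts through scalars and the powers of one element, so $\dim V_1=1$. Thus a factor of type (b) is either identically $1$, or is the factor of the same type for a character of $E^\times$.

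Now regard one of these factors as a function of a unitary character of $E^\times$, cut off at conductor $\le k$. It is the Mellin transform of an integrable function of $y$, of class $\mathcal C^{\exp}$ in $(y,k)$.

- For type (b), this function is the normalized characteristic function of $1+\mathfrak p_E^k$, plus a function of the valuation that is finitely supported or a decaying geometric progression.
- For type (a), subtract from $\psi_E(\pm y)1_{|y|\le R}$ its average over $\mathfrak o_E^\times$, and multiply by a power of $|y|_E$. By (4.4), and after inverting $y$ if necessary, this accounts for the ramified characters. A multiple of the characteristic function of one coset of $\mathfrak o_E^\times$ accounts for the unramified ones.

Half-integral exponents are handled by separating parities.

We add characters with factor $1$ to make the family faithful, and apply Lemma 4.4.1. Our term becomes the integral over a torus of $\Xi\,\beta_\kappa$ times a $\mathcal C^{\exp}$-function of $(y,r)$. The character $\beta_\kappa$ has finite order $m$. It is therefore constant on the finitely many cosets of the $m$-th powers, and these are semialgebraic.

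When $\Xi$ is the characteristic function of a ball, the sum of all the terms is thus a $\mathcal C^{\exp}$-function of the ball and of $r$. For large $r$ it equals $K_\rho(\Xi)$. Closure under limits finishes the proof. ∎

## Appendix A. An idempotent in the Burnside ring

Call a compact Lie group *virtually abelian* if its identity component is a torus.

**A.1. Proposition.** *Let $U$ be a compact Lie group. There are finitely many closed virtually abelian subgroups $M_i$ and rational numbers $c_i$ such that*
$$\sum_ic_i\,\mathrm{Eu}\,(U/M_i)^\Lambda=1$$
*for every closed virtually abelian subgroup $\Lambda\subset U$.*

*Proof.* Let $\Phi(U)$ be the space of conjugacy classes of closed subgroups of finite index in their normalizers, with the topology induced by the Hausdorff metric. Tom Dieck's theorem [tD; LMS, V.2] states that the functions $\Lambda\mapsto\mathrm{Eu}\,(U/M)^\Lambda$, for $M\in\Phi(U)$, span the space of locally constant functions $\Phi(U)\to\mathbb Q$.

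The virtually abelian classes form an open subset of $\Phi(U)$. Indeed, by the theorem of Montgomery and Zippin, every subgroup sufficiently close to $\Lambda$ is conjugate into $\Lambda$.

They also form a closed subset. A virtually abelian $\Lambda$ is the product of its identity component and a finite subgroup, so it is the closure of an increasing union of finite groups. By Jordan's theorem, it satisfies $[x^m,y^m]=1$ for an integer $m$ depending only on $U$. This identity passes to Hausdorff limits. It implies virtual commutativity, because the $m$-th power map of a compact connected Lie group is surjective.

The characteristic function of this subset is therefore $\sum_ic_i\,\mathrm{Eu}\,(U/M_i)^\Lambda$, with pairwise nonconjugate $M_i\in\Phi(U)$ and nonzero $c_i$. If $M_i$ is maximal in this list up to conjugacy, then the value at $M_i$ is $c_i\,|N_U(M_i)/M_i|\neq0$. So the maximal $M_i$ are virtually abelian, and hence all of them are.

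Finally, let $\Lambda$ be virtually abelian and of infinite index in its normalizer. Replace it by the preimage of a circle in $N_U(\Lambda)/\Lambda$. The identity component remains solvable, hence a torus. Taking fixed points of a circle does not change Euler characteristics. The dimension increases, so after finitely many steps we reach an element of $\Phi(U)$. ∎
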